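\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{\bf Bowen's Formula, Lagrange and Markov Dynamical Spectra for Singular-Hyperbolic Attractors}
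\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the Hausdorff and box dimensions of every singular-hyperbolic attractor of a $C^1$ three-dimensional flow equal $2+\gamma$, where $\gamma>0$ is the root of Bowen's equation for the stable direction. This was conjectured by Ara\'ujo, Galatolo and Pacifico. For $C^2$ flows we show, without perturbing the flow, that the Lagrange and Markov dynamical spectra contain intervals for an open and dense set of functions. We also show that the analogue of Hall's ray can fail for an open set of functions.
\end{abstract}

\section{Introduction}

The Lorenz equations \cite{Lor}
\[
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z
\]
are the basic example of a flow with an attractor in which regular orbits accumulate on an equilibrium. The mechanism behind this was isolated in the \emph{geometric Lorenz models} of \cite{ABS,GW}. Morales, Pacifico and Pujals \cite{MPP} showed that all robust attractors with equilibria in dimension three are \emph{singular-hyperbolic}: over the attractor the tangent bundle splits as $E^s\oplus E^{cu}$, where the line $E^s$ is contracted and area in the plane $E^{cu}$ is expanded (see Section~\ref{s:prelim}). By Tucker's theorem \cite{Tu}, the attractor of the Lorenz equations belongs to this class.

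Computations put the dimension of the Lorenz attractor near $2.06$ \cite{Vi}. For Lorenz-type models, Afraimovich and Pesin \cite{AfP} related the dimension to topological pressure, and Steinberger \cite{St} computed the local dimension of invariant measures. Moreira, Pacifico and Roma\~na \cite{MPR} proved that geometric Lorenz attractors have Hausdorff dimension strictly greater than $2$. Recently Rego and Varandas \cite{RV} extended this inequality to $C^{1+\alpha}$ attracting sets modeled by Gibbs--Markov maps, a class which includes singular-hyperbolic attracting sets and also Rovella attractors.

The exact value for a general singular-hyperbolic attractor is the subject of a conjecture of Ara\'ujo, Galatolo and Pacifico \cite[Section~7]{AGP}: it should be given by Bowen's formula \cite{Bo79}, as it is for hyperbolic attractors of surface maps \cite{MM}. Our first result proves this conjecture. We write $HD$ for Hausdorff dimension, $BD$ for box dimension and $P$ for topological pressure.

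\begin{maintheorem}\label{TA}
Let $\Lambda$ be a singular-hyperbolic attracting set of a $C^1$ vector field $X$ on a $3$-manifold. Then the equation
\[
P\big(X^1|_\Lambda,\ \gamma\log\|DX^1|E^s\|\big)=0
\]
has a unique root $\gamma$, this root is positive, and
\[
HD(\Lambda)=BD(\Lambda)=2+\gamma .
\]
\end{maintheorem}

The proof uses neither a global cross-section nor a one-dimensional quotient map, and it works in every dimension. Let $f=X^{n_0}$ with $n_0$ a large integer, and let $\mm(A)=\|A^{-1}\|^{-1}$. Put
\[
\varphi^+=\log\|Df|E^s\|,\qquad \varphi^-=\log\mm(Df|E^s),
\]
and define $\gamma^\pm$ by $P(f|_\Lambda,\gamma^\pm\varphi^\pm)=0$. Theorem~\ref{TA} is a particular case of the following statement.

\begin{theorem}\label{T1}
Let $\Lambda$ be a sectional-hyperbolic attracting set of a $C^1$ vector field, and let $k=\dim E^{cu}$. Then
\[
k<k+\gamma^-\le HD(\Lambda)\le\overline{BD}(\Lambda)\le k+\gamma^+ .
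\]
\end{theorem}

The two bounds agree when $\dim E^s=1$, and more generally when the flow is conformal on $E^s$. Otherwise we do not obtain an exact value. The formula has the following consequences.

\begin{maincorollary}\label{CB}
In the setting of Theorem~\ref{TA}:
\begin{itemize}
\item[(a)] the dimension of the continuation $\Lambda_Y$ of $\Lambda$ is a continuous function of the vector field $Y$ in the $C^1$ topology;
\item[(b)] if $X$ is $C^2$ and $\Lambda$ is an attractor containing a singularity, then $2<HD(\Lambda)<3$.
\end{itemize}
\end{maincorollary}

Item (b) sharpens, for $C^2$ fields, the theorem of \cite{AAPP} that these attractors have zero volume.

\medskip
Our second subject comes from Diophantine approximation. The classical Lagrange and Markov spectra are the sets of finite values of the upper limit and of the supremum of a certain function along the orbits of the continued fraction shift \cite{CF}. Hall \cite{Hall} proved, by adding two Cantor sets, that they contain a half-line, now called \emph{Hall's ray}. For a flow and a continuous function $F$, the corresponding \emph{dynamical spectra} are
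\[
\cL(F)=\Big\{\limsup_{t\to+\infty}F(X^tx):x\in\Lambda\Big\},\qquad
\cM(F)=\Big\{\sup_{t\in\RR}F(X^tx):x\in\Lambda\Big\}.
\]
One has $\cL(F)\subset\cM(F)$, because the maximum of $F$ on an $\omega$-limit set belongs to $\cM(F)$.

Moreira and Roma\~na \cite{MR} found intervals in the spectra of typical horseshoes of dimension greater than $1$. Their theorem has been applied to Anosov flows \cite{Ro}, to geometric Lorenz attractors \cite{MPR} and to the attracting sets of \cite{RV}. In each case the flow must first be perturbed, so nothing follows for a prescribed system such as the Lorenz equations. We remove the perturbation.

\begin{maintheorem}\label{TC}
Let $\Lambda$ be any singular-hyperbolic attractor of a $C^2$ vector field on a $3$-manifold $M$, and let $\eps>0$. There is an open set $\cH\subset C^1(M,\RR)$, with $\cH\cap C^r$ dense in $C^r(M,\RR)$ for every $1\le r\le\infty$, such that for each $F\in\cH$ both $\cL(F)$ and $\cM(F)$ contain a non-trivial interval lying above $\max_\Lambda F-\eps$.
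\end{maintheorem}

This covers the Lorenz attractor itself. Since we allow $\Lambda$ to have no singularities, it also covers all transitive $C^2$ Anosov flows in dimension three.

For a residual set of functions, then, intervals of the spectra accumulate at $\max_\Lambda F$. One may hope for a Hall's ray, that is, a whole interval ending at $\max_\Lambda F$. This is false in general.

\begin{maintheorem}\label{TD}
Let $\Lambda$ be a geometric Lorenz attractor, as in Section~\ref{s:hall}, whose eigenvalues $\lambda_2<\lambda_3<0<\lambda_1$ satisfy $\lambda_1+\lambda_2<\lambda_3$. For a non-empty open set of $C^1$ functions $F$, there are intervals disjoint from $\cM(F)$ accumulating at $\max_\Lambda F$ from below.
\end{maintheorem}

Several ideas are borrowed. The lower bound in Theorem~\ref{T1} compares entropy with a Lyapunov exponent, as in Young \cite{Yo}, and uses Liao's charts scaled by the speed of the flow (see \cite{GY}). In Theorem~\ref{TC}, the reduction to an intersection of Cantor sets goes back to \cite{Hall,MR}. We produce the intersection by a strategy of the kind used in Schmidt's game \cite{Sch}, played on a uniformly perfect set as in \cite{BFKRW}.

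\subsection{Organization of the text}
Section~\ref{s:prelim} contains the definitions and two lemmas on backward orbits. Theorem~\ref{T1}, Theorem~\ref{TA} and Corollary~\ref{CB} are proved in Section~\ref{s:bowen}. Section~\ref{s:spectra} is devoted to Theorem~\ref{TC}, and Section~\ref{s:hall} to Theorem~\ref{TD}.

\section{Preliminary results: sectional-hyperbolic sets}\label{s:prelim}

Let $M$ be a closed Riemannian manifold and $X$ a $C^1$ vector field with flow $X^t$. A non-empty compact invariant set $\Lambda$ is \emph{attracting} if $\Lambda=\bigcap_{t\ge0}X^t(U)$ for an open set $U$ with $X^t(\overline U)\subset U$ for $t>0$. We may take $\partial U$ smooth and transverse to $X$. For $Y$ near $X$ we put $\Lambda_Y=\bigcap_{t\geq0}Y^t(U)$. An \emph{attractor} is a transitive attracting set. Only the flow in $U$ matters, so attractors in $\RR^3$ are included. We write $\Sing$ for the set of singularities in $\Lambda$.

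\begin{definition}
The set $\Lambda$ is \emph{sectional-hyperbolic} if its singularities are hyperbolic and there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^{cu}$, with $\dim E^s\ge1$ and $k=\dim E^{cu}\ge2$, and constants $C_0\geq1$, $\theta>0$ such that, for $t\ge0$, $x\in\Lambda$ and $v,w\in E^{cu}_x$,
\begin{equation}\label{e:def}
\begin{gathered}
\|DX^t|E^s_x\|\le C_0e^{-\theta t}\min\{1,\mm(DX^t|E^{cu}_x)\},\\
|DX^tv\wedge DX^tw|\ge C_0^{-1}e^{\theta t}|v\wedge w| .
\end{gathered}
\end{equation}
When $\dim M=3$ we say \emph{singular-hyperbolic}.
\end{definition}

From now on $\Lambda$ is a sectional-hyperbolic attracting set. We use two groups of known facts.
\begin{itemize}
\item[(H1)] One has $X(x)\in E^{cu}_x$ on $\Lambda$, and compact invariant subsets of $\Lambda$ without singularities are hyperbolic. For $Y$ $C^1$-close to $X$ the set $\Lambda_Y$ is sectional-hyperbolic, and its splitting is continuous in $(Y,x)$. See \cite{MPP,AP}.
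\item[(H2)] The flow is entropy expansive on $\Lambda$, so continuous potentials have ergodic equilibrium states. The entropy $h_{top}(Y^1|_{\Lambda_Y})$ is positive and is continuous in $Y$ for the $C^1$ topology. See \cite[Theorems A, B, C]{PYY}.
\end{itemize}

\subsection{Properties of the map $f$}
Fix an integer $n_0$ with $C_0e^{-\theta n_0}\le\frac14$ and let $f=X^{n_0}$. Then $\varphi^-\le\varphi^+\le-\log4$. Hence $s\mapsto P(f|_\Lambda,s\varphi^\pm)$ is continuous and strictly decreasing, and it has a unique zero $\gamma^\pm$. The variational principle and (H2) give
\begin{equation}\label{e:var}
\gamma^\pm=\sup_{\mu}\frac{h_\mu(f)}{-\int\varphi^\pm d\mu}>0,
\end{equation}
where $\mu$ ranges over the ergodic measures of $f|_\Lambda$.

For $x\in\Lambda$ write $x_j=f^{-j}x$ and, for $0\le n\le\infty$,
\[
B_n(x,\eps)=\{y\in M: d(f^{-j}y,x_j)\le\eps\ \text{ for all integers } 0\le j\le n\}.
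\]
On $T_xM$ we use the norm $\|w\|=\max\{|w^s|,|w^{cu}|\}$, which is uniformly equivalent to the Riemannian norm. The letter $C$ denotes positive constants that may change from line to line.

\begin{lemma}\label{l:pairs}
Given $\eta>0$, there are $\eps_0,C>0$ such that the following hold for all $x\in\Lambda$ and $n\ge1$.
\begin{itemize}
\item[(a)] If $y,y'\in B_n(x,\eps_0)$, then $w=\exp_x^{-1}y-\exp_x^{-1}y'$ satisfies
\[
|w^s|\le\max\{|w^{cu}|,\,Cr_n(x)\},\qquad\text{where }\ r_n(x)=\exp\sum_{j=1}^n(\varphi^+(x_j)+\eta).
\]
\item[(b)] If $y,y'\in B_{n-1}(x,\eps_0)$, then
\[
d(f^{-n}y,f^{-n}y')\le C\,d(y,y')\exp\sum_{j=1}^n(\eta-\varphi^-(x_j)).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $w_j=\exp_{x_j}^{-1}f^{-j}y-\exp_{x_j}^{-1}f^{-j}y'$. By uniform continuity of $Df$,
\[
w_{j-1}=Df(x_j)w_j+o(1)\|w_j\|,
\]
where $o(1)\to0$ uniformly as $\eps_0\to0$. Recall that $\|Df|E^s\|\le\frac14\mm(Df|E^{cu})$ and that $\mm(Df)$ is bounded below. So for small $\eps_0$ the inequality $|w_j^s|\le|w_j^{cu}|$ implies $|w_{j-1}^s|\le|w_{j-1}^{cu}|$.

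Thus if $|w_0^s|>|w_0^{cu}|$, then $\|w_j\|=|w_j^s|$ for all $j\le n$, and $|w^s_{j-1}|\le e^{\varphi^+(x_j)+\eta}|w_j^s|$. This proves (a). For (b), domination shows that the norm of $Df(x_j)^{-1}$ is $e^{-\varphi^-(x_j)}$. Hence $\|w_j\|\le e^{\eta-\varphi^-(x_j)}\|w_{j-1}\|$.
\end{proof}

\subsection{Unstable discs}
For a regular point $x\in\Lambda$ put $N_x=E^{cu}_x\cap X(x)^\perp$. The next lemma is a weak unstable manifold theorem which needs only $C^1$ regularity.

\begin{lemma}\label{l:disc}
Let $\mu$ be an ergodic measure of $f|_\Lambda$ with $\mu(\Sing)=0$, and let $\eps>0$. For $\mu$-almost every $x$, the set $B_\infty(x,\eps)$ contains a bi-Lipschitz image of a $k$-dimensional ball.
\end{lemma}

\begin{proof}
The ratio $|X(fx)|/|X(x)|$ is bounded above and below on regular points. By Birkhoff's theorem $\frac1n\log|X(x_n)|$ converges almost everywhere, and by Poincar\'e recurrence the limit is $0$. So for almost every $x$,
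\begin{equation}\label{e:sum}
S(x):=\sum_{n\ge0}3^{-n}\frac{|X(x)|^2}{|X(x_n)|^2}<\infty .
\end{equation}

For a regular point $y\in\Lambda$ let $H_y=E^s_y\oplus N_y$, and consider the chart $\iota_y(v)=\exp_y(|X(y)|v)$. In this chart the vector field is a unit vector at the origin, it is uniformly transverse to $H_y$ there, and its $C^1$ norm on a fixed small ball is bounded independently of $y$. Therefore the projection $\pi_y$ onto $H_y$ along orbits is defined on a ball of uniform size. It moves $v$ for a time $O(\|v\|)$, and $D\pi_y(v)$ tends to the linear projection along $X(y)$ as $v\to0$, uniformly in $y$.

It follows that $P_y=\pi_{fy}\circ\iota_{fy}^{-1}\circ f\circ\iota_y$ maps a uniform ball of $H_y$ into $H_{fy}$ and fixes $0$. As $v\to0$, its derivative $DP_y(v)$ tends uniformly in $y$ to
\[
A_y=\frac{|X(y)|}{|X(fy)|}\,\big(Df|E^s_y\oplus\psi_y\big),
\]
where $\psi_y:N_y\to N_{fy}$ is $Df$ followed by orthogonal projection. Since $\psi_y$ is a quotient of $Df|E^{cu}_y$, we have $\mm(\psi_y)\ge\mm(Df|E^{cu}_y)$. Also $|\psi_yv|\,|X(fy)|\ge4|v|\,|X(y)|$ by \eqref{e:def}. So $a_y=\mm(A_y|N_y)$ is bounded below and
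\[
\|A_y|E^s_y\|\le \frac{a_y}4,\qquad a_y\ge4\,\frac{|X(y)|^2}{|X(fy)|^2}.
\]

Compose $P_y-A_y$ with the radial retraction onto a small ball of uniform radius $\rho$. This gives a map $\tilde P_y:H_y\to H_{fy}$ which equals $P_y$ on that ball and for which $\tilde P_y-A_y$ is $a_y/4$-Lipschitz. Call \emph{graph} the graph of a $1$-Lipschitz map $N_y\to E^s_y$ fixing $0$. The difference of two points of a graph is mapped by $\tilde P_y$ to a difference whose $N$-component is at least $\frac34a_y$ times the original norm, and whose $E^s$-component is at most $\frac12a_y$ times that norm. By the Lipschitz inverse function theorem, $\tilde P_y$ maps graphs onto graphs.

Push the flat graph at $x_j$ forward to each $x_n$, $n\le j$, and let $j\to\infty$ along a diagonal subsequence given by the Arzel\`a--Ascoli theorem. We obtain graphs $\Gamma_n\subset H_{x_n}$ with $\tilde P_{x_{n+1}}(\Gamma_{n+1})=\Gamma_n$. The successive preimages $v_n\in\Gamma_n$ of a point $v_0\in\Gamma_0$ satisfy
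\[
\|v_n\|\le3^{-n}\frac{|X(x)|^2}{|X(x_n)|^2}\|v_0\|,\qquad\text{so}\qquad\sum_n\|v_n\|\le S(x)\|v_0\| .
\]
If $S(x)\|v_0\|<\rho$, all $v_n$ lie where $\tilde P=P$. Then $f^{-n}\iota_x(v_0)=X^{\tau_n}\iota_{x_n}(v_n)$ with $|\tau_n|\le CS(x)\|v_0\|$. Hence $X^t\iota_x(v_0)\in B_\infty(x,\eps)$ for all sufficiently small $t\in\RR$ and $v_0\in\Gamma_0$. Since $(t,v)\mapsto X^t\iota_x(v)$ is a local diffeomorphism at $0\in\RR\times H_x$, the lemma follows.
\end{proof}

\section{Bowen's formula and proof of Theorem \ref{T1}}\label{s:bowen}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
In view of \eqref{e:var}, it suffices to prove two claims.

\begin{claim}
$\overline{BD}(\Lambda)\le k+\gamma^+$.
\end{claim}

Let $s>\gamma^+$. Choose $0<\eta<\log2$ with $P(f|_\Lambda,s(\varphi^++\eta))<0$, and take $\eps_0$ from Lemma~\ref{l:pairs}. Call $E\subset\Lambda$ \emph{$n$-separated} if $x'\notin B_n(x,\eps_0)$ for distinct $x,x'\in E$. Let $Z_n$ be the supremum of $\sum_{x\in E}r_n(x)^s$ over such sets. The pressure is negative, so $Z=\sum_nZ_n<\infty$.

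Given a small $\rho>0$, let $\Lambda_n$ be the set of $x\in\Lambda$ for which $n$ is the first integer with $r_n(x)\le\rho$. These sets partition $\Lambda$, and $r_n\ge\rho/C$ on $\Lambda_n$. Let $E_n$ be a maximal $n$-separated subset of $\Lambda_n$. Then the sets $B_n(x,\eps_0)$, with $x\in E_n$ and $n\geq1$, cover $\Lambda$, and
\[
\sum_n\#E_n\le C\rho^{-s}Z .
\]
For $x\in E_n$, divide $E^{cu}_x$ into cubes of side $\rho$. By Lemma~\ref{l:pairs}(a), the points of $B_n(x,\eps_0)$ whose $E^{cu}$-coordinate lies in a given cube form a set of diameter at most $C\rho$. At most $C\rho^{-k}$ cubes are needed. So $\Lambda$ is covered by $C\rho^{-k-s}$ sets of diameter at most $C\rho$, which proves the claim.

\begin{claim}
Let $\mu$ be ergodic for $f|_\Lambda$, with $h=h_\mu(f)>0$, and put $\chi=-\int\varphi^-d\mu$. Then $HD(\Lambda)\ge k+h/\chi$.
\end{claim}

Note that $\mu(\Sing)=0$. Fix $0<\eta<h$ and take $\eps_0$ from Lemma~\ref{l:pairs}. By the Brin--Katok formula \cite{BK} for $f^{-1}$,
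\[
\lim_{\eps\to0}\liminf_{n\to\infty}-\frac1n\log\mu(B_n(x,\eps))=h\quad\text{almost everywhere}.
\]
Combine this with Birkhoff's theorem and Lemma~\ref{l:disc}. We find an arbitrarily small $\eps<\eps_0/2$, constants $c,C>0$ and a set $G$ of positive outer measure such that, for $x\in G$ and $n\geq0$:
\begin{itemize}
\item[(i)] $\mu(B_n(x,3\eps))\le Ce^{-n(h-\eta)}$;
\item[(ii)] $-\sum_{j=1}^n\varphi^-(x_j)\le n(\chi+\eta)+C$;
\item[(iii)] every countable cover $\{V_i\}$ of $B_\infty(x,\eps)$ has $\sum_i(\diam V_i)^k\ge c$.
\end{itemize}
For small $\eps$, points of $B_\infty(x,\eps)$ have all their backward $f$-iterates in $U$. Therefore $B_\infty(x,\eps)\subset\Lambda$.

Let $\{V_i\}$ be a countable cover of $\Lambda$ by sets of small diameters $\rho_i>0$. Let $G_i$ be the set of $x\in G$ such that $B_\infty(x,\eps)$ meets $V_i$. Take $x,x'\in G_i$, and points $y\in B_\infty(x,\eps)\cap V_i$ and $y'\in B_\infty(x',\eps)\cap V_i$. By (ii), Lemma~\ref{l:pairs}(b) and induction on $n$,
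\[
d(f^{-n}y,f^{-n}y')\le C_1\rho_ie^{n(\chi+2\eta)}\le\eps\qquad\text{for }0\le n\le n_i,
\]
where $C_1$ is a constant and $n_i$ is the largest integer for which the second inequality holds. Thus $x'\in B_{n_i}(x,3\eps)$. By (i), $G_i$ lies in a Borel set $B_i$ with
\[
\mu(B_i)\le C\rho_i^{\,s},\qquad s=\frac{h-\eta}{\chi+2\eta}.
\]
By (iii), $\sum_i\rho_i^k\mathbf 1_{B_i}\ge c$ on $G$. Integrating, we get $C\sum_i\rho_i^{k+s}\ge c\,\mu^*(G)>0$. Hence $HD(\Lambda)\ge k+s$. Letting $\eta\to0$ proves the claim and the theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TA}]
Here $k=2$ and $\dim E^s=1$. So $\varphi^+=\varphi^-=\sum_{j=0}^{n_0-1}\varphi\circ X^j$, where $\varphi=\log\|DX^1|E^s\|$. Thus $P(f|_\Lambda,s\varphi^\pm)=n_0P(X^1|_\Lambda,s\varphi)$, and $\gamma^+=\gamma^-=\gamma$.
\end{proof}

For the continuity of the dimension we shall compare $\gamma$ with the entropy of a time change.

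\begin{lemma}\label{l:time}
If $\dim M=3$ and $a:M\to(0,\infty)$ is smooth, then $\Lambda$ is singular-hyperbolic for $Z=X/a$.
\end{lemma}

\begin{proof}
We have $y:=Z^t(x)=X^\tau(x)$, where $\int_0^\tau a(X^sx)\,ds=t$. In particular $\tau/t$ is bounded above and below. Differentiating in $x$,
\begin{equation}\label{e:time}
DZ^tv=DX^\tau v-\Big(\int_0^\tau da(DX^sv)\,ds\Big)Z(y).
\end{equation}
So $E^{cu}$ is invariant for $DZ^t$. The Jacobian of $DZ^t$ on it is $a(x)/a(y)$ times that of $DX^\tau$, which gives area expansion.

For $v\in E^s_x$ put $\tilde v=v+\big(\int_0^\infty da(DX^sv)\,ds\big)Z(x)$. By \eqref{e:time}, $DZ^t\tilde v=\widetilde{DX^\tau v}$. Thus the vectors $\tilde v$ form a continuous invariant complement of $E^{cu}$, contracted at the same rate as $DX^\tau|E^s$ up to a constant. For domination, \eqref{e:time} for negative times gives
\[
\|DZ^{-t}|E^{cu}_y\|\le C(1+\tau)\max_{0\le s\le\tau}\|DX^{-s}|E^{cu}_y\|,
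\]
while \eqref{e:def} gives $\|DX^\tau|E^s_x\|\,\|DX^{-s}|E^{cu}_y\|\le C_0^2e^{-\theta\tau}$ for $0\le s\le\tau$. The singularities remain hyperbolic.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{CB}]
(a) Let $\varphi_Y=-\frac1{n_0}\log\|DY^{n_0}|E^s_Y\|$. Averaging a $Y^{n_0}$-invariant measure along the flow changes neither its entropy nor the integral of $\varphi_Y$. So \eqref{e:var} becomes
\[
\gamma(Y)=\sup_\mu\frac{h_\mu(Y^1)}{\int\varphi_Y\,d\mu},
\]
where $\mu$ ranges over the flow-invariant measures on $\Lambda_Y$. Given $\eta>0$, choose a smooth $a>0$ with $(1-\eta)a<\varphi_X<(1+\eta)a$ on $\Lambda$. By (H1), the same inequalities hold for $\varphi_Y$ on $\Lambda_Y$ when $Y$ is near $X$. By Abramov's formula \cite{Ab}, the topological entropy of $Y/a$ on $\Lambda_Y$ is
\[
h(Y)=\sup_\mu\frac{h_\mu(Y^1)}{\int a\,d\mu}.
\]
Hence $(1-\eta)\gamma(Y)\le h(Y)\le(1+\eta)\gamma(Y)$. Lemma~\ref{l:time} and (H2) show that $h(Y)\to h(X)$ as $Y\to X$. Since $\eta$ is arbitrary, $\gamma(Y)\to\gamma(X)$.

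(b) Suppose $\gamma=1$. By (H2) there is an ergodic measure $\mu$ with $h_\mu(f)=-\int\varphi^+d\mu>0$. Its Lyapunov exponents along $E^{cu}$ are zero, in the flow direction, and a positive number. So $\mu$ satisfies Pesin's entropy formula for $f^{-1}$. By Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LY}, its conditional measures on strong stable manifolds are equivalent to length. Thus $\operatorname{supp}\mu$ contains a neighborhood of $x$ in $W^{ss}(x)$ for almost every $x$. By recurrence it contains all of $W^{ss}(x)$, and by continuity of the local strong stable manifolds this holds for every $x\in\operatorname{supp}\mu$.

The compact invariant set $K=X^{[0,n_0]}(\operatorname{supp}\mu)\subset\Lambda$ is therefore a union of strong stable manifolds. It contains no singularity $\sigma$: along the invariant curve $W^{ss}(\sigma)$ the field $X$ would be tangent to $E^s$, contradicting (H1). So $K$ is hyperbolic and contains the weak stable manifolds of its points. The local unstable manifolds of the points of $K$ then fill a neighborhood of $K$. By transitivity, this neighborhood contains a point whose $\alpha$-limit set is $\Lambda$. Hence $\Lambda=K$, which is impossible because $\Lambda$ contains a singularity.
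\end{proof}

\section{Lagrange and Markov spectra: proof of Theorem \ref{TC}}\label{s:spectra}

In this section $\dim M=3$, $X$ is $C^2$ and $\Lambda$ is an attractor. We recall some further known facts.
\begin{itemize}
\item[(P1)] Each $\sigma\in\Sing$ has one positive eigenvalue $\lambda_\sigma$ and two negative ones \cite{MPP,AP}.
\item[(P2)] $\Lambda$ is the homoclinic class of a periodic orbit, that is, the closure of its transverse homoclinic points \cite{ArP}; see also \cite[Chapter 6]{AP}.
\item[(P3)] $E^{cu}$ is $\nu$-H\"older on $\Lambda$ for some $\nu\in(0,1)$. The local weak stable manifolds of the points of a small cross-section through a point of $\Lambda$ cut a $C^1$ foliation on it \cite{APPV,AM}.
\item[(P4)] For a horseshoe of a $C^2$ surface diffeomorphism, the local unstable curves extend to a $C^1$ foliation of a neighborhood. The horseshoe meets a local stable curve in a regular Cantor set \cite[Chapter 4, Appendix 1]{PT}.
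\end{itemize}

The plan is as follows. Near a suitable homoclinic point, the points with past in a fixed horseshoe cut each level curve of the function in a uniformly perfect set. We show that every such set contains a point whose future avoids both the singularities and the maximum of the function.

\subsection{Uniformly perfect sets and normal curves}

\begin{definition}
Let $0<\kappa<1$. A compact set $A\subset\RR$ with more than one point is \emph{$\kappa$-perfect} if, for all $a\in A$ and $0<r\le\diam A$, there is $a'\in A$ with $\kappa r\le|a-a'|\le r$.
\end{definition}

If the absolute difference quotients of a map $A\to\RR$ lie in an interval $[D,D']$ with $D>0$, then the image of a $\kappa$-perfect set is $(\kappa D/D')$-perfect. By bounded distortion, for a regular Cantor set there is $\kappa$ such that each of its points lies in arbitrarily small $\kappa$-perfect subsets.

A \emph{normal curve} is a regular $C^1$ curve $\zeta$ in $\Lambda\setminus\Sing$ tangent to the line field $N$. Its \emph{speed} is $|\zeta'\wedge X|$, and it is a \emph{unit} curve if the speed is $1$. Let $\Delta(x)$ be the derivative at $t=0$ of $\log|\det DX^t|E^{cu}_x|$. This function is $\nu$-H\"older by (P3). If $\zeta$ is a unit normal curve, then $s\mapsto X^{t(s)}\zeta(s)$ is normal exactly when
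\begin{equation}\label{e:ode}
t'(s)=-\frac{\langle DX^{t(s)}\zeta'(s),X\rangle}{|X|^2},
\end{equation}
with $X$ evaluated at $X^{t(s)}\zeta(s)$. For $t(s)\ge0$ the speed of the new curve is
\begin{equation}\label{e:J}
J(s)=\exp\int_0^{t(s)}\Delta(X^t\zeta(s))\,dt\ \ge\ C_0^{-1}e^{\theta t(s)} .
\end{equation}

\subsection{Avoiding the singularities and a given point}

Fix $p\in\Lambda$ and a periodic orbit $\cO\subset\Lambda$ not containing $p$. Choose $\varpi\in(0,1)$ with $\varpi\lambda_\sigma\le\theta$ for all $\sigma\in\Sing$, and then $\eta>0$ so small that
\begin{equation}\label{e:eta}
1-\frac{(1+\eta)(1+\eta-\varpi)}{1-\eta}>\frac\varpi2 .
\end{equation}
Let $B_\sigma\subset B'_\sigma$ be the open balls of radii $r_0$ and $2r_0$ about $\sigma$, and let $B=\bigcup_\sigma B_\sigma$. We take $r_0$ so small that the sets $X^{[0,1]}(\overline{B'_\sigma})$ are pairwise disjoint, miss $\cO$, and miss $p$ if $p$ is regular. We also require that, whenever $X^{[0,\tau]}(y)\subset B'_\sigma$,
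\begin{equation}\label{e:sing}
\|DX^\tau(y)\|\le Ce^{(1+\eta)\lambda_\sigma\tau},\qquad \dist(y,W_\sigma)\le Ce^{-(1-\eta)\lambda_\sigma\tau},
\end{equation}
where $W_\sigma$ is a fixed compact disc in the local stable manifold of $\sigma$. The first estimate is Gronwall's inequality in an adapted norm. For the second, use coordinates in which the stable manifold is $\{\xi=0\}$, so that $\dot\xi=(\lambda_\sigma+O(r_0))\xi$.

Given $c>0$, call a unit normal curve $\zeta:[-c,c]\to\Lambda$ \emph{admissible} if $\zeta(0)\notin B$.

\begin{proposition}\label{p:game}
Let $0<\kappa<1$. For every sufficiently small $c$ there is a compact set $Q\subset\Lambda\setminus(\Sing\cup\{p\})$ with the following property. If $\zeta$ is admissible and $A$ is $\kappa$-perfect, with $0\in A$ and $\diam A\ge c$, then the forward orbit of $\zeta(a)$ is contained in $Q$ for some $a\in A\cap[-c,c]$.
\end{proposition}

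\begin{proof}
Let $m=\#(\Sing\cup\{p\})$ and $L=32(2/\kappa)^m$. Choose $T\ge2$ with $C_0^{-1}e^{\theta(T-1)}\ge L$. Let $\cZ$ be the union of the discs $X^{-T}(W_\sigma)$ and, if $p$ is regular, of the curve $X^{[-T-1,0]}(p)$. So $\cZ$ has $m$ pieces. Put $\delta=c^{1+\eta}$. The constants $C$ below depend neither on $c$ nor on $\zeta$.

We say that $s_0\in[-c/2,c/2]$ is \emph{safe} for $\zeta$ if $\dist(\zeta(s),\cZ)>\delta$ whenever $|s-s_0|\le c/L$.

\begin{claim}\label{c:safe}
Among any $m+1$ points of $[-c/2,c/2]$ with mutual distances at least $4c/L$, one is safe.
\end{claim}

For small $c$, admissible curves lie in the compact set $\Omega$ of points of $\Lambda$ at distance at least $r_0/2$ from $\Sing$. In particular $|\zeta'|$ is bounded above and below. Let $S$ be a piece of $\cZ$. At a point of $S\cap\Omega$ its tangent space is $\RR X$ or $E^s\oplus\RR X$, and so does not contain $N$. Hence $S\cap\Omega$ is covered by finitely many balls, each carrying a $C^1$ function which vanishes on $S$ and whose derivative along $N$ is bounded away from zero.

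For small $c$, an admissible curve that comes $\delta$-close to $S$ lies well inside one of these balls. Therefore $\{s:\dist(\zeta(s),S)\le\delta\}$ has diameter at most $C\delta<2c/L$. This set meets at most one of the $m+1$ intervals of radius $c/L$ about the given points. The claim follows.

\begin{claim}\label{c:step}
There are a compact set $Q\subset\Lambda\setminus(\Sing\cup\{p\})$ and a number $\epsilon(c)$, tending to $0$ with $c$, with the following property. If $s_0$ is safe for an admissible curve $\zeta$, there are an admissible curve $\hat\zeta$ and a $C^1$ map $g:[-c,c]\to[-c,c]$ such that:
\begin{itemize}
\item[(i)] $g(0)=s_0$ and $0<g'\le1/L$;
\item[(ii)] $|\log g'(\xi)-\log g'(\xi')|\le\epsilon(c)\,(|\xi-\xi'|/c)^\nu$ for all $\xi,\xi'$;
\item[(iii)] for each $\xi$, an orbit segment in $Q$ of duration at least $1$ leads from $\zeta(g(\xi))$ to $\hat\zeta(\xi)$.
\end{itemize}
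\end{claim}

Let $y=\zeta(s_0)$ and let $\tau\ge0$ be the first time with $X^{T+\tau}y\notin B$. If $\tau=0$, put $E=1$. Otherwise $X^Ty$ lies in some $B_\sigma$, and we put $E=e^{\lambda_\sigma\tau}$. In that case $\dist(X^Ty,W_\sigma)\ge\delta/C$, because $s_0$ is safe. By \eqref{e:sing}, in both cases
\[
E\le C\delta^{-1/(1-\eta)},\qquad \tau\le C\log(1/c).
\]
Let $\ell=ce^{-\theta\tau}/L$ and $I=[s_0-\ell,s_0+\ell]$. Since $\ell\le cE^{-\varpi}$, inequality \eqref{e:eta} gives
\begin{equation}\label{e:thin}
\ell E^{1+\eta}\le cE^{1+\eta-\varpi}\le Cc^{\varpi/2}.
\end{equation}

We show next that
\begin{equation}\label{e:der}
\|DX^t(\zeta(s))\|\le CE^{1+\eta}\qquad\text{for } s\in I,\ 0\le t\le T+\tau+1 .
\end{equation}
This is clear if $\tau=0$. If $\tau>0$, consider the largest subinterval of $I$ containing $s_0$ on which $X^{[T,T+\tau]}\zeta(s)\subset B'_\sigma$. There \eqref{e:der} holds by \eqref{e:sing}. So by \eqref{e:thin} these orbits stay within $Cc^{\varpi/2}<r_0/2$ of the orbit of $y$. The subinterval is therefore all of $I$.

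Since $X^{T+\tau}y\notin B$, it follows that $|X|$ is bounded below at the points $X^t\zeta(s)$ with $s\in I$ and $|t-T-\tau|\le1$. In this region the right side of \eqref{e:ode} is at most $CE^{1+\eta}$ in absolute value. By \eqref{e:thin}, equation \eqref{e:ode} has a solution on all of $I$ with
\[
t(s_0)=T+\tau,\qquad |t(s)-T-\tau|<1,\qquad |t'(s)|\le CE^{1+\eta}.
\]
By \eqref{e:J} and the choice of $T$, the normal curve $X^{t(s)}\zeta(s)$ has speed $J\ge Le^{\theta\tau}=c/\ell$. We may thus define $g:[-c,c]\to I$ by $g(0)=s_0$ and $g'=1/(J\circ g)$. The curve $\hat\zeta(\xi)=X^{t(g(\xi))}\zeta(g(\xi))$ is admissible, and $g'\le\ell/c\le1/L$. This gives (i).

For $s,s'\in I$, formula \eqref{e:J}, estimate \eqref{e:der} and the H\"older continuity of $\Delta$ give
\[
|\log J(s)-\log J(s')|\le C(T+\tau+1)\big(E^{1+\eta}|s-s'|\big)^\nu+CE^{1+\eta}|s-s'| .
\]
Since $|g(\xi)-g(\xi')|\le\ell|\xi-\xi'|/c$, item (ii) follows from \eqref{e:thin}, with $\epsilon(c)=Cc^{\nu\varpi/2}\log(1/c)$.

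Finally, let $Q$ be the closure of the union of all the segments $X^{[0,t(s)]}\zeta(s)$, $s\in I$, obtained from all admissible curves and all safe parameters. These segments start in $\Omega$ and last at most $C\log(1/c)$, so $Q$ contains no singularity. Suppose $p$ is regular. Up to time $T+1$ the segments stay at distance at least $\delta/C$ from $p$, because $\dist(\zeta(s),\cZ)>\delta$. After that time they lie in $X^{[0,1]}(B'_\sigma)$. So $p\notin Q$, and the claim is proved.

\medskip
Take $c$ so small that $\epsilon(c)\sum_{i\ge0}L^{-i\nu}\le\log2$. Starting from $\zeta_0=\zeta$ and $h_0=\mathrm{id}$, we construct admissible curves $\zeta_j$ and maps $h_j=g_0\circ\dots\circ g_{j-1}$ with $a_j:=h_j(0)\in A$.

Suppose $\zeta_j$ and $h_j$ are given, and let $D=h_j'(0)\le1$. By (i) and (ii), $D/2\le h_j'\le2D$ on $[-c,c]$. So $h_j([-c/2,c/2])$ contains the interval of radius $r=Dc/4$ about $a_j$. For $i=0,\dots,m$, choose a point of $A$ whose distance from $a_j$ lies between $\kappa(\kappa/2)^ir$ and $(\kappa/2)^ir$. These points have mutual distances at least $(\kappa/2)^mr$. Their preimages under $h_j$ thus have mutual distances at least $(\kappa/2)^mc/8=4c/L$. By Claim~\ref{c:safe}, one preimage is safe for $\zeta_j$. Applying Claim~\ref{c:step} to it gives $g_j$ and $\zeta_{j+1}$, with $a_{j+1}\in A$.

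The intervals $h_j([-c,c])$ are nested and shrink to the point $a=\lim a_j\in A$. By (iii), the forward orbit of $\zeta(a)$ passes successively through the points $\zeta_j(h_j^{-1}(a))$ and never leaves $Q$.
\end{proof}

Let $\Sigma_q$ be a small cross-section through a point $q\in\cO$, with return map $R$. On the local unstable curve of $q$ the map $R^2$ is a $C^2$ expansion, so it is $C^1$ linearizable. Hence a short piece of this curve has a $C^1$ parametrization $u\mapsto q_u$, $u\in[-1,1]$, with $q_0=q$ and $R^2(q_u)=q_{\lambda u}$ for $|u|\le1/\lambda$, where $\lambda>1$. The curve lies in $\Lambda$, since $\Lambda$ is attracting.

\begin{corollary}\label{c:G}
If this curve is short enough, then for every $\kappa\in(0,1)$ there is a compact set $Q$, with $\cO\subset Q\subset\Lambda\setminus(\Sing\cup\{p\})$, such that
\[
\cG=\{u\in[-1,1]: X^t(q_u)\in Q\text{ for all }t\ge0\}
\]
meets every $\kappa$-perfect set $A$ with $\dist(0,A)\le\diam A\le\frac14$.
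\end{corollary}

\begin{proof}
Slide the curve along the flow, for small times, to obtain a normal curve through $q$. If it is short, its speed varies by a factor of at most $2$. Moreover the sliding segments, and the segments from $q_u$ to $q_{\lambda u}$, lie in a compact neighborhood $Q_0$ of $\cO$ in $\Lambda$ which misses $B\cup\{p\}$.

Choose $n\ge0$ with $\frac1{4\lambda}<\lambda^n\diam A\le\frac14$. Then $\lambda^nA\subset[-\frac12,\frac12]$. In the unit parametrization of the normal curve, this set is $\kappa/2$-perfect. Its diameter and its distance from the endpoints are bounded below independently of $A$. Apply Proposition~\ref{p:game}, with a small $c$ independent of $A$, to the subcurve centered at a point of this set. Then add $Q_0$ to the resulting compact set.
\end{proof}

\subsection{Intervals in the spectra}

To pass from Markov values to Lagrange values we use the flow version of a lemma of Bowen \cite{Bo75}. A compact invariant set $H$ is \emph{chain transitive} if any two of its points are joined by pseudo-orbits in $H$ with arbitrarily small jumps.

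\begin{lemma}\label{l:omega}
If $H\subset\Lambda\setminus\Sing$ is compact, invariant and chain transitive, then $H=\omega(y)$ for some $y\in\Lambda$.
\end{lemma}

\begin{proof}
The maximal invariant set in a small compact neighborhood of $H$ lies in $\Lambda$, and it is hyperbolic by (H1). Take a bi-infinite pseudo-orbit in $H$ with small jumps, such that the jumps tend to zero in the future and every forward tail is dense in $H$. By the shadowing lemma \cite{FH}, it is shadowed, with a bi-Lipschitz reparametrization, by the orbit of a point $y\in\Lambda$.

Pass to limits along sequences of times tending to $+\infty$. We see that each orbit in $\omega(y)$ shadows a true orbit in $H$, and that each orbit in $H$ is shadowed by an orbit in $\omega(y)$. By expansiveness of hyperbolic sets, the two orbits coincide in both cases.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TC}]
Let $\cH$ be the $C^1$-interior of the set of functions satisfying the conclusion. Given $F\in C^r(M,\RR)$, we show that arbitrarily $C^r$-small smooth perturbations bring $F$ into $\cH$. Subtract a small non-negative smooth function that vanishes only at one maximum point of $F|_\Lambda$. We may then assume that $F|_\Lambda$ has a unique maximum point $p$.

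\medskip\noindent\emph{Step 1: a horseshoe avoiding $p$.}
By (P2) and the Birkhoff--Smale theorem, $\Lambda$ contains a suspended horseshoe each of whose periodic orbits has homoclinic class $\Lambda$. It contains two disjoint subhorseshoes. Let $K$ be one that does not contain $p$. Choose a periodic orbit $\cO\subset K$ with $p\notin W^s(\cO)$, and take $q\in\cO$ and $\Sigma_q$ as above.

Fix a coordinate $v$ on the local stable curve of $q$ in $\Sigma_q$, with $v(q)=0$. Let $K^s\subset\RR$ be the trace of $K$ on this curve. By (P4) there is $\kappa_0$ such that $K^s$ has arbitrarily small $\kappa_0$-perfect subsets containing $0$. Let $Q$ and $\cG$ be given by Corollary~\ref{c:G} for $\kappa=\kappa_0/4$.

\medskip\noindent\emph{Step 2: a compact set on which $F$ is below its maximum.}
Let $Z_0$ be a compact neighborhood of $K\cup Q$ in $M$ with $p\notin Z_0$. The maximal invariant set $Q_\infty$ in $Q$ is hyperbolic. Take its local strong unstable curves $W^{uu}_{loc}(x)$ so short that their backward orbits stay in $Z_0$. These curves lie in $\Lambda$.

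Each $x\in Q_\infty$ is accumulated by homoclinic points of $\cO$, and near $x$ their local weak stable discs have uniform size. One of these discs therefore crosses $W^{uu}_{loc}(x)$ transversally, and the crossing persists for nearby points of $Q_\infty$. By compactness, there is a compact forward invariant set $D\subset W^s(\cO)$ which meets $W^{uu}_{loc}(x)$ for every $x\in Q_\infty$. Put $Z=(Z_0\cup D)\cap\Lambda$. Then $p\notin Z$, so $\max_ZF<F(p)$.

\medskip\noindent\emph{Step 3: a homoclinic point.}
Homoclinic points of $\cO$ are dense in $\Lambda$. So there is one, $z$, with
\begin{equation}\label{e:z}
F(z)>\max_ZF,\qquad F(z)>\max_\Lambda F-\eps/2 .
\end{equation}
The orbit of $z$ tends to $\cO\subset Z$ in both directions, so we may assume that $z$ maximizes $F$ on its orbit.

We perturb $F$ twice in a small ball about $z$, which meets this orbit in a single short segment. First add a small multiple of $\beta_0\,(1-d(\cdot,z)^2)$, where $0\le\beta_0\le1$ is a bump function equal to $1$ near $z$. Now $z$ is the only maximum on its orbit, and $F(z)-F(X^tz)\ge t^2/C$ for small $t$. Then add a much smaller smooth function $F_1$ with $F_1(z)=0$ and $dF_1(X(z))=0$. It is $O(t^2)$ along the orbit, so $z$ remains the only maximum. Choosing $dF_1(z)$ generically, we arrange that $dF(z)$ vanishes neither on $E^s_z$ nor on $N_z$. Both \eqref{e:z} and $dF(X(z))=0$ still hold.

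\medskip\noindent\emph{Step 4: coordinates near $z$.}
The forward orbit of $z$ crosses $\Sigma_q$ at points of the local stable curve arbitrarily close to $q$. Near such a point, project along the foliation in (P3) onto the curve $\{q_u\}$. Pulling back by the flow, we obtain a $C^1$ submersion $u$ on a small cross-section $\Sigma$ through $z$. In the same way, the backward orbit of $z$ and the foliation in (P4) extend the coordinate $v$ to a $C^1$ submersion on $\Sigma$.

The curves $\{u=0\}\subset W^s(\cO)$ and $\{v=0\}\subset W^u(\cO)$ are transverse at $z$. So $(u,v)$ are $C^1$ coordinates centered at $z$, and by Step 3,
\[
a:=\partial_uF(z)\ne0,\qquad b:=\partial_vF(z)\ne0 .
\]
Call $w=(u,v)$ \emph{good} if $u\in\cG$ and $v\in K^s$. A good point near $z$ lies in the unstable manifold of a point of $K$, and hence in $\Lambda$. It has $\alpha(w)\subset K$ and $\omega(w)\subset Q_\infty$. If the two crossings of $\Sigma_q$ were chosen close enough to $q$, then the orbit of $w$ lies in $Z$ outside a fixed bounded interval of times.

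Choose $\rho>0$ so that the following holds for $G=F$, and hence for all $G$ in a $C^1$-neighborhood of $F$: for $|u|,|v|,|\tau|\le\rho$,
\[
a^{-1}\partial_u\,G(X^\tau(u,v))\in(\tfrac23,\tfrac43),\qquad b^{-1}\partial_v\,G(X^\tau(u,v))\in(\tfrac23,\tfrac43).
\]
Put $\Phi_G(w)=\max_{|\tau|\le\rho}G(X^\tau w)$. This function need not be differentiable. However, as a maximum of the functions above, it has difference quotients in $a\cdot[\frac23,\frac43]$ with respect to $u$, and in $b\cdot[\frac23,\frac43]$ with respect to $v$.

Since $z$ is the only maximum on its orbit, there is $\eps_1\in(0,\eps/10)$ such that $F<F(z)-3\eps_1$ on $Z$ and on $\{X^\tau z:|\tau|\ge\rho\}$. Choose $\rho'<\rho$ so that every good $w\in[-\rho',\rho']^2$ satisfies $F(w)>F(z)-\eps_1$, and $F(X^\tau w)<F(z)-3\eps_1$ for $|\tau|\ge\rho$. From now on let $G$ lie in the above neighborhood, with $|G-F|<\eps_1$. For these good points,
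\begin{equation}\label{e:markov}
\sup_{\tau\in\RR}G(X^\tau w)=\Phi_G(w)>\max\Big\{\max_ZG,\ \max_\Lambda G-\eps\Big\}.
\end{equation}

\noindent\emph{Step 5: an interval of Markov values.}
Take a $\kappa_0$-perfect set $A_0$ with $0\in A_0\subset K^s$, whose diameter $d$ satisfies $d\le\rho'$ and $\frac52|b/a|\,d\le\min\{\rho',\frac18\}$. Let $t$ be any number with
\begin{equation}\label{e:int}
|t-\Phi_G(0,0)|\le|b|\,d/3 .
\end{equation}
For $v\in A_0$ we have $|\Phi_G(0,v)-t|\le\frac53|b|d$. So the equation $\Phi_G(u,v)=t$ has a unique solution $u_t(v)$, and $|u_t(v)|\le\frac52|b/a|d$. Moreover
\[
\frac12\Big|\frac ba\Big|\le\frac{|u_t(v)-u_t(v')|}{|v-v'|}\le2\Big|\frac ba\Big|\quad(v\neq v'),\qquad |u_t(0)|\le\frac12\Big|\frac ba\Big|d .
\]
Thus $A=u_t(A_0)$ is $\kappa_0/4$-perfect, and $\dist(0,A)\le\diam A\le\frac14$. By Corollary~\ref{c:G}, $A$ meets $\cG$. This gives a good point $w\in[-\rho',\rho']^2$ with $\Phi_G(w)=t$. By \eqref{e:markov}, $t\in\cM(G)$ and $t>\max_\Lambda G-\eps$.

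\medskip\noindent\emph{Step 6: these values are Lagrange values.}
Take $x\in\omega(w)\subset Q_\infty$ and $w'\in W^{uu}_{loc}(x)\cap D$. The orbit of $w'$ lies in $Z$, with $\alpha(w')\subset\omega(w)$ and $\omega(w')=\cO\subset K$. Let $H$ be the union of $K$ with the closures of the orbits of $w$ and $w'$. It is a compact invariant subset of $\Lambda$ without singularities.

The sets $K$ and $\omega(w)$ are chain transitive. The orbit of $w$ leads from the first to the second, and the orbit of $w'$ leads back. So $H$ is chain transitive, and $H=\omega(y)$ for some $y\in\Lambda$ by Lemma~\ref{l:omega}. By \eqref{e:markov},
\[
\limsup_{\tau\to+\infty}G(X^\tau y)=\max_HG=t .
\]
Hence $\cL(G)$ contains the whole interval \eqref{e:int} for every $G$ in a $C^1$-neighborhood of $F$. That is, $F\in\cH$.
\end{proof}

\section{Absence of Hall's ray: proof of Theorem \ref{TD}}\label{s:hall}

We use the geometric model described in \cite[Section 2]{MPR}. Put $\alpha=-\lambda_3/\lambda_1<1$ and $\beta=-\lambda_2/\lambda_1$. The hypothesis of Theorem~\ref{TD} reads $\beta>\alpha+1$. The return map to the square $[-\frac12,\frac12]^2$ is $(x,y)\mapsto(f_L(x),g_L(x,y))$, defined for $x\neq0$. On each side of $0$, the function $f_L$ is increasing and affine in $|x|^\alpha$, and $g_L$ is affine in $(|x|^\alpha,y|x|^\beta)$. Furthermore
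\[
f_L(0^\pm)=\mp\tfrac12,\qquad f_L'>\sqrt2,\qquad f_L(-\tfrac12)>-\tfrac12 .
\]
The image of $\{x>0\}$ is a cusp. Its tip $p\in\Lambda$ lies on $\{x=-\frac12\}$. We show that the cusp is too thin for the forward orbits to be steered as in Section~\ref{s:spectra}. The next lemma refines the interval-cutting argument of \cite[Section 2]{MPR}.

\begin{lemma}\label{l:cut}
For small $\delta>0$ there is an interval $I\subset[\delta,2\delta]$, with $|I|\ge\delta^{1+1/\alpha}(\log\frac1\delta)^{-C}$, such that some positive iterate of $f_L$ is defined on $-\frac12+I$ and maps it into $(-\frac12,-\frac12+\frac\delta{10})$.
\end{lemma}

\begin{proof}
Fix a small $\eps_0>0$ and let $I_0=-\frac12+[\delta,2\delta]$. While $|I_i|<\eps_0$, we choose $I_i'\subset I_i$ as follows and put $I_{i+1}=f_L(I_i')$.

If $\dist(I_i,0)\ge|I_i|^{1/2}$, let $I_i'=I_i$. Then $\log f_L'$ varies by at most $|I_i|^{1/2}$ on $I_i'$.

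Otherwise let $I_i'$ be the quarter of $I_i$ farthest from $0$. Then $\dist(I_i',0)\ge|I_i'|$, so $\log f_L'$ varies by at most $1$ on $I_i'$. Also $|x|\le2|I_i|^{1/2}$ on $I_i$, so for small $\eps_0$,
\[
|I_{i+1}|\ge C^{-1}|I_i|^{(1+\alpha)/2}\ge|I_i|^{(2+\alpha)/3}.
\]

In both cases $|I_{i+1}|\ge\sqrt2|I_i|$. Hence the process stops at some $I_n$ with $|I_n|\geq\eps_0$, the sum $\sum_i|I_i|^{1/2}$ is bounded, and the second case occurs at most $C\log\log\frac1\delta$ times. So a subinterval of $I_0$ is mapped diffeomorphically onto $I_n$ by $f_L^n$, with derivative at most $\delta^{-1}(\log\frac1\delta)^C$.

Since $f_L$ is expanding, the iterated preimages of $0$ are dense. Fix finitely many of them so that every interval of length $\eps_0$ contains one in its middle third. For such a point $\xi\in I_n$, an iterate of bounded order maps $(\xi,\xi+\delta^{1/\alpha}/C)\subset I_n$ into $(-\frac12,-\frac12+\frac\delta{10})$. Pull this interval back to $I_0$.
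\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TD}]
Extend the section slightly past $p$. By the form of the return map, there are affine coordinates $(s,\bar y)$ centered at $p$, with $s=x+\frac12$, in which the points of $\Lambda$ near $p$ satisfy
\[
s\ge0,\qquad|\bar y|\le Cs^{\beta/\alpha}\le s/4 .
\]
Add the flow time $\tau$ to get coordinates on a small flow box $|s|,|\bar y|,|\tau|\le\rho$. Choose a $C^1$ function $F_0$ which equals $-s-\tau^2$ on the box and is negative on $\Lambda\setminus\{p\}$.

Let $F$ be $C^1$-close to $F_0$, and put $\Phi(s,\bar y)=\max_{|\tau|\le\rho}F(s,\bar y,\tau)$. The difference quotients of $\Phi$ lie in $[-2,-\frac12]$ with respect to $s$, and in $[-1,1]$ with respect to $\bar y$. So, with $m=\Phi(0,0)$, at points of $\Lambda$ we have
\begin{equation}\label{e:tip}
m-\tfrac94s\le\Phi(s,\bar y)\le m-\tfrac14s .
\end{equation}
Outside the box, $F|_\Lambda$ is bounded away from $m$ from below. Hence $m=\max_\Lambda F$.

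For small $\delta$ take $I$ from Lemma~\ref{l:cut}, and let $s_*$ be any point of its middle third. Put $t=\Phi(s_*,0)\in[m-4\delta,m-\delta/2]$, and suppose that $t\in\cM(F)$. By compactness there is an orbit in $\Lambda$ on which $F$ attains the maximum value $t$. This orbit passes through a point $(s,\bar y,0)$ with $\Phi(s,\bar y)=t$. By \eqref{e:tip}, $s\le16\delta$. Therefore
\[
\tfrac12|s-s_*|\le|\Phi(s,0)-\Phi(s_*,0)|=|\Phi(s,0)-\Phi(s,\bar y)|\le C\delta^{\beta/\alpha}.
\]
Since $\beta/\alpha>1+1/\alpha$, the right side is much smaller than $|I|$, so $s\in I$. The orbit then returns to the cusp at a point with first coordinate in $(0,\delta/10)$. By \eqref{e:tip}, at this return $\Phi>m-\delta/2\ge t$, a contradiction.

As $s_*$ varies, the values $t$ fill an interval in $[m-4\delta,m-\delta/2]$ disjoint from $\cM(F)$. Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
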